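\documentclass[12pt]{amsart}
\usepackage{latexsym,amsmath,amssymb}

\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[$W^{2-\epsilon,p}$ Isometric embeddings]
{$W^{2-\epsilon,p}$ Isometric embeddings in a codimension independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $h$-principle for isometric immersions and embeddings of class $C^1\cap W^{1+s,p}$, for any $s<1$ and $2\leq p<\infty$, in codimension $Cp/(1-s)^3$. This codimension serves for all compact manifolds of all dimensions. For fixed $s\in(1/2,1)$ and all $2\leq p\leq\infty$, the least codimension in which such maps are dense among the $C^1$ isometric immersions of $n$-manifolds is comparable to $\min\{n,p\}$.
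\end{abstract}

\maketitle

\section{Introduction}\label{intro}

An isometric immersion of an $n$-dimensional Riemannian manifold into $\R^{n+k}$ solves $\frac12n(n+1)$ equations with $n+k$ unknowns. In the smooth category this count is decisive, and a general metric requires a codimension $k$ of order $n^2$. Even a flat torus has no $C^2$ isometric immersion unless $k\geq n$, as Tompkins proved in 1939 (cf. \cite{T}).

In 1954 and 1955 Nash and Kuiper showed that the count is irrelevant for $C^1$ maps. As soon as $k\geq1$, every short immersion is a uniform limit of $C^1$ isometric immersions (cf. \cite{N,K}). It has since been a central problem to find how much codimension each degree of regularity between $C^1$ and $C^2$ requires.

In codimension one, Conti, De Lellis and Sz\'ekelyhidi proved the Nash--Kuiper theorem in $C^{1,\alpha}$ for $\alpha<1/(1+n+n^2)$, confirming an announcement of Borisov. Cao, Hirsch and Inauen improved this exponent, and Inauen reached $1/(2n-1)$ (cf. \cite{CLS,CHI,I}). Gromov has suggested that the threshold is $1/2$ (cf. \cite{G}). In codimension $k$, Lewicka and Li obtained $\alpha<k/(k+n^2+n)$ (cf. \cite{LL}). All these exponents tend to zero when $k$ is fixed and $n$ grows.

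K\"all\'en was the first to reach every $\alpha<1$, in large codimension (cf. \cite{Ka}). For balls, Mart\'inez lowered the codimension to $\frac12n(n+1)$ (cf. \cite{M}). After the two-dimensional result of Lewicka \cite{L}, the best bound known to us is the following.

\begin{theorem}[Cao, Hirsch, Inauen, Lewicka \cite{CHIL}; see also \cite{IL}]
Let $\alpha<1$ and $k\geq\frac12n(n-1)+1$. Every strictly short immersion into $\R^{n+k}$ of an $n$-ball with a $C^2$ metric is a uniform limit of $C^{1,\alpha}$ isometric immersions.
\end{theorem}

In each of these works a fixed positive amount of regularity costs a codimension of order $n^2$. Our main result is that the dimension disappears from the problem when the regularity is measured in $L^p$, however large the finite exponent $p$ is.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $0<s<1$, $2\leq p<\infty$ and
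\[k\geq\frac{C_0\,p}{(1-s)^3}.\]
Let $M$ be a compact smooth manifold of any dimension $n$, with or without boundary, and let $g$ be a metric of class $C^\beta$ with $\beta>2s$. Then every $C^1$ isometric immersion $(M,g)\rightarrow\R^{n+k}$ is a $C^1$ limit of isometric immersions of class $C^1\cap W^{1+s,p}$.

Consequently, every short immersion (embedding) $(M,g)\rightarrow\R^{n+k}$ is a uniform limit of isometric immersions (embeddings) of that class.
\end{theorem}

The result is global and makes no assumption on the normal bundle. For rough metrics it has K\"all\'en's range $s<\beta/2$. It shows, for instance, that the flat tori of all dimensions embed isometrically, with regularity $W^{2-\epsilon,p}$, in one and the same codimension $k(\epsilon,p)$.

The linear growth in $p$ cannot be improved. To state this, write $W^{1+s,\infty}=C^{1,s}$. Let $k_*(n,s,p)$ be the least $k\geq1$ such that, on every compact smooth Riemannian $n$-manifold, the isometric immersions into $\R^{n+k}$ of class $C^1\cap W^{1+s,p}$ are $C^1$ dense among those of class $C^1$.

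\begin{theorem}\label{order}
There is an absolute constant $C_1$ such that, for $n\geq2$, $\frac12<s<1$ and $2\leq p\leq\infty$,
\[\frac{2s-1}{4}\,\min\{n,p\}\leq k_*(n,s,p)\leq\frac{C_1}{(1-s)^4}\,\min\{n,p\}.\]
\end{theorem}

Thus the integrability exponent takes the place of the dimension whenever it is the smaller of the two. At $p=\infty$ the upper bound gives the $C^{1,\alpha}$ $h$-principle in a codimension linear in $n$, for each fixed $\alpha<1$.

Earlier work on Sobolev isometric immersions has mostly concerned rigidity; see Jerrard and Pakzad \cite{JP}, Li, Pakzad and Schikorra \cite{LPS}, Newell and Nguyen \cite{NN} and the references therein. We do not settle Gromov's question in codimension one. Nor do we know whether the codimension in Theorem \ref{main} can be chosen independently of $s$.

\section{Main ingredients and sketch of proof}

\subsection{Heuristics of the method}

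For a map $u$ we write $du^2$ for the induced metric, and we call $D=g-du^2$ the defect. Nash writes $D$ as a sum of at least $\frac12n(n+1)$ primitive terms $A^2d\psi^2$. To add all of them at one frequency, each needs normal directions of its own. This is the origin of the quadratic codimension.

A tangential displacement changes the defect by a symmetric gradient and uses no normal direction. With such displacements we push each primitive term onto a family of thin strips, which fill a fraction $1/\lambda$ of the volume. We translate each family at random. A given point then lies in more than $j$ families with probability at most $\lambda^{-j}$, provided $\lambda$ is large. The dimension only affects how large $\lambda$ has to be.

Terms with disjoint supports can share their normal directions. So about $j$ normal directions reduce the defect by a large factor $\tau^{-1}$ outside a set of relative measure $\lambda^{-j}$. If $\lambda^{-j}\leq\tau^p$, the $L^p$ norm does not notice this set.

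Three difficulties have to be overcome.
\begin{itemize}
\item[(i)] Concentration on strips raises the frequency. We therefore concentrate on $J$ successive scales and add the spirals only once, at the end. The loss in the exponent is then of order $1/J$.
\item[(ii)] Concentration also raises the supremum of the defect, which would destroy the $C^1$ convergence. We first lower the defect by folding a single normal coordinate many times. Folding produces strips of bounded amplitude.
\item[(iii)] On the exceptional set the new defect is very anisotropic. We therefore measure all derivatives with the defect itself as the metric.
\end{itemize}

Several tools come from earlier work. The spirals and the primitive terms are Nash's. Removing oscillatory errors by symmetric gradients is the method of \cite{CHI}. The passage from the linearized problem to immersions follows the same pattern as \cite{IL}. Intermittent building blocks, and linear corrections that separate the directions, are familiar from fluid mechanics (cf. \cite{BV,GR}). We also use H\"ormander's slowly varying metrics \cite[Section 1.4]{H}, random translations as in \cite{FF}, and iterated folds as in the theory of origami maps (cf. \cite{DMP}).

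We will use the Nash--Kuiper theorem in the following two forms.

\begin{theorem}[cf. \cite{N,K} and {\cite[Theorem 1.1]{CLS}}]\label{nk}
\
\begin{itemize}
\item[(a)] Let $M$ be compact, $g$ continuous and $k\geq1$. Every short immersion (embedding) into $\R^{n+k}$ is a uniform limit of $C^1$ isometric immersions (embeddings).
\item[(b)] Let $B$ be the closed unit ball with the Euclidean metric $e$, and let $f_0:B\rightarrow\R^{n+1}$ be smooth. If $\|df_0^2-e\|_0$ is small enough, there is a $C^1$ isometric immersion $f$ with $\|f-f_0\|_{C^1}\leq C(n)\|df_0^2-e\|_0^{1/2}$.
\end{itemize}
\end{theorem}

Section \ref{inductivestep} states the inductive step and Section \ref{lemmata} collects the auxiliary results. The perturbation is built in Section \ref{theperturbation} and added to the immersion in Section \ref{proofproposition}. Theorems \ref{main} and \ref{order} are proved in Sections \ref{proofmain} and \ref{obstruction}.

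\section{The inductive step}\label{inductivestep}

We take $M$ closed; a boundary is dealt with at the end of Section \ref{proofmain}. Fix a smooth metric $g_*$ with Levi-Civita connection $\nabla$. For a covariant tensor $T$, possibly vector valued, $|T|$ denotes its norm with respect to $g_*$, and $|T|_D$ its norm with respect to another metric $D$. If $T$ has rank $r$, then
\begin{equation}\label{compare}
D'\geq tD\quad\Longrightarrow\quad|T|_{D'}\leq t^{-r/2}|T|_D.
\end{equation}
The same rule applies to each slot separately. We write $\xi^2=\xi\otimes\xi$, and $\odot$ is the symmetric product.

The following integers depend only on $s$ and $p$:
\[J=\Big\lceil\frac{24}{1-s}\Big\rceil,\qquad j=\lceil p(2J^2+2)\rceil,\qquad k_0=4j+5,\qquad R=6J^2+7.\]
The proof needs $k\geq Jk_0$. Since $Jk_0\leq9pJ^3$, this follows from the hypothesis of Theorem \ref{main} with $C_0=9\cdot25^3$.

There are two more parameters, a large $\lambda$ and a small $\eta$. They are chosen in this order and stay fixed throughout the iteration. Constants $C,c$ may depend on the data in Theorem \ref{main}, on $g_*$ and on the order of a derivative. They never depend on $\lambda$, on $\eta$, or on the immersions, defects and heights below. Constants $C_\lambda$ may also depend on $\lambda$. Put
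\[\tau=\lambda^{-2J^2-2},\qquad\Lambda=\lambda^{J^2+3J+10},\qquad\sigma=\frac{\tau^{1/2}}{\lambda\Lambda}=\tau\lambda^{-3J-10}.\]
Then
\begin{equation}\label{numbers}
\tau^{1/2}\Lambda=\lambda^{3J+9},\qquad\lambda^{1-R}=\tau^3,\qquad\lambda^{-j}\leq\tau^p,\qquad\sigma^J\geq\tau^{J+2}.
\end{equation}

Consider a smooth metric $D$ and a number $h>0$, which we call the height, and always write $G=h^{-2}D$. The pair $(D,h)$ is {\em admissible} if
\begin{gather}
h\,g_*\leq D\leq\eta^2g_*,\label{A1}\\
|\nabla^mG|_G=h^m|\nabla^mD|_D\leq1\qquad\textrm{for }1\leq m\leq R.\label{A2}
\end{gather}
For a smooth map $u$ we set
\[[u]_{D,h}=\max_{2\leq m\leq R+1}\sup_Mh^{-1}|\nabla^mu|_G=\max_{2\leq m\leq R+1}\sup_Mh^{m-1}|\nabla^mu|_D.\]

Let $u_0:M\rightarrow\R^{n+k}$ be a smooth immersion with $\frac12g\leq du_0^2\leq2g$, and let $\zeta:M\rightarrow[0,1]$ be smooth. A {\em block} is a smooth field $\nu$ of linear isometries from $\R^{k_0}$ into the normal spaces of $u_0$, defined near $\supp\zeta$. It is {\em clean} for $(u,D,h)$ if
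\[|\nu^T\nabla^mu|_G\leq\tau^2h\quad\textrm{on }\supp\zeta,\qquad2\leq m\leq R+1.\]
Each step uses up one clean block.

\begin{proposition}\label{induction}
Let $\lambda$ be large and then $\eta$ small. Suppose that $(D,h)$ is admissible, that $u$ is smooth with
\[|du-du_0|\leq\eta,\qquad[u]_{D,h}\leq\tau^{-1},\]
that $\nu$ is a clean block, and that
\begin{equation}\label{slow}
|\nabla^m\zeta|_G+|\nabla^m\nu|_G\leq\eta\quad\textrm{on }\supp\zeta,\qquad1\leq m\leq R+1.
\end{equation}
Then there is a smooth $z:M\rightarrow\R^{n+k}$, depending smoothly on a uniformly distributed point $t$ of a finite-dimensional cube, such that
\[u'=u+z,\qquad D'=D+du^2-du'^2,\qquad h'=\sigma h\]
have the following properties.
\begin{itemize}
\item[(i)] $\frac\tau2D\leq D'\leq2D$, and $(D',h')$ satisfies \eqref{A2}.
\item[(ii)] If $\zeta(x)=1$, then $D'(x)\leq\frac18D(x)$. Moreover, $D'(x)\leq2\tau D(x)$ with probability at least $1-\tau^p$.
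\item[(iii)] $[u']_{D',h'}\leq\tau^{-1}$, and every clean block orthogonal to $\nu$ is still clean for $(u',D',h')$.
\item[(iv)] $|\nabla^mz|_G\leq C_\lambda h$ for $m=0,1,2$.
\end{itemize}
\end{proposition}

\section{Technical lemmata}\label{lemmata}

Until the end of Section \ref{proofproposition} the pair $(D,h)$ is admissible. For $\mu\geq1$ we write
\[T=O(A;\mu)\qquad\textrm{if}\qquad|\nabla^mT|_G\leq CA\mu^m\quad\textrm{for all }m\geq0.\]
We write $O_r(A;\mu)$ if this is claimed only for $m\leq r$. In a product the amplitudes $A$ multiply and the larger frequency $\mu$ prevails. The chain rule takes the following form: if $|F^{(m)}|\leq CAB^m$ for all $m\geq0$ and $dX=O(\omega;B\omega)$, then $F(X)=O(A;B\omega)$.

For $x\in M$ choose a linear isometry $L:\R^n\rightarrow(T_xM,G_x)$. We call $y\mapsto\exp_x(Ly)$ the {\em chart at} $x$, where $\exp$ is the exponential map of $g_*$.

\begin{lemma}[Charts]\label{charts}
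On a ball $|y|\leq c$ the following holds.
\begin{itemize}
\item[(a)] The Christoffel symbols of $\nabla$, and their derivatives of each order, are at most $C\eta$.
\item[(b)] $|G_{il}-\delta_{il}|\leq C|y|$, and the derivatives of $G_{il}$ up to order $R$ are bounded.
\item[(c)] Let $|df|\leq C$, $A\geq1$ and $r\geq2$. Up to a change of constant, the bounds $|\nabla^mf|_G\leq CAh$ for $2\leq m\leq r$ are equivalent to the bounds $|\partial_y^mf|\leq CAh$ for $2\leq m\leq r$.
\end{itemize}
\end{lemma}

\textsc{Proof:} by \eqref{A1} we have $|L|\leq h^{1/2}\leq\eta$ and $|L^{-1}|\leq\eta/h$ with respect to $g_*$. Let $\Gamma$ be the Christoffel symbols in $g_*$-normal coordinates $x^1,\ldots,x^n$. Those of the chart are $L^{-1}\Gamma(Ly)(L\,\cdot,L\,\cdot)$, which gives (a). Part (b) follows from (a), \eqref{A2} and a continuity argument along rays.

For (c) we use the identity
\[\partial_y^2f-\nabla^2f=\sum_l\Gamma^l(Ly)(L\,\cdot,L\,\cdot)\,\partial_{x^l}f.\]
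The coefficients on the right and all their $y$-derivatives are at most $Ch$. Also $|\partial_{x^l}f|\leq C$ and $|\partial_y^m\partial_{x^l}f|\leq C\eta h^{-1}|\partial_y^{m+1}f|$. Differentiating the identity and using (a), we obtain (c) by induction on $m$. \qed

\medskip
In particular the notation $O(A;\mu)$ may be read with coordinate derivatives in these charts.

Choose a maximal $\lambda^{-1}$-separated set $\{x_b\}$ for the distance of $G$. Let $B_b(\rho)$ be the ball $|y|<\rho/\lambda$ in the chart at $x_b$. On such balls $G$ is almost Euclidean. Hence the $B_b(2)$ cover $M$, and each $B_b(4)$ meets at most $C(n)$ of the others. So we can colour the $B_b(4)$ with $C(n)$ colours in such a way that balls of one colour are disjoint. Normalizing bump functions, we also obtain functions $\chi_b=O(1;\lambda)$, supported in $B_b(3)$, with $\sum\chi_b^2=1$.

\begin{lemma}[Metric decomposition]\label{decomposition}
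There are $N=N(n)$ and functions $\psi_1,\ldots,\psi_N$, with $d\psi_a=O(1;\lambda)$, such that the following holds. Let $\mu\geq\lambda$ and let $S=O(1;\mu)$ be a symmetric tensor with $|S-G|_G\leq c$. Then
\[S=\sum_{a=1}^NA_a^2\,d\psi_a^2,\qquad A_a=O(1;\mu),\]
where $A_a$ depends smoothly on $S$. On $\supp A_a$ we have $\nabla^2\psi_a=O(\eta;1)$.
\end{lemma}

\textsc{Proof:} fix vectors $n_l\in\R^n$ such that the $n_l\otimes n_l$ form a basis of the symmetric matrices in which the identity has positive coordinates. Let $\Gamma_l$ be the coordinate functionals. The index $a$ runs over the pairs consisting of a colour and an $l$. Summing over the balls of that colour, each in its own chart, put
\[\psi_a=\sum_b\hat\chi_b\;n_l\cdot y,\qquad A_a=\sum_b\chi_b\,\Gamma_l(S)^{1/2}.\]
Here $\hat\chi_b=O(1;\lambda)$ equals one on $B_b(3)$ and is supported in $B_b(4)$. The claims follow from Lemma \ref{charts} (a) and (b). \qed

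\begin{lemma}[Smoothing]\label{smoothing}
There is a symmetric tensor $\tilde G=O(1;\lambda)$ with $G-\tilde G=O_R(\tau^3;\lambda)$. If $|du|\leq C$ and $[u]_{D,h}\leq\tau^{-1}$, there is a smooth map $\tilde u$ with
\[u-\tilde u=O_{R+1}(\tau^2\lambda^{-2}h;\lambda),\qquad|\nabla^{R+2}\tilde u|_G\leq C\tau^2\lambda^Rh.\]
\end{lemma}

\textsc{Proof:} in the chart at $x_b$ let $G_b$ and $u_b$ be the Taylor polynomials of $G$ and $u$, of degrees $R-1$ and $R$ respectively. Put $\tilde G=\sum\chi_b^2G_b$ and $\tilde u=\sum\chi_b^2u_b$. On $B_b(3)$, Lemma \ref{charts} and Taylor's theorem give
\[G_b=O(1;1),\qquad G-G_b=O_R(\lambda^{-R};\lambda),\qquad u-u_b=O_{R+1}(\tau^{-1}\lambda^{-R-1}h;\lambda).\]
By \eqref{numbers} this proves all the claims but the last.

Lemma \ref{charts} (c), applied to $u_b$, gives $|\nabla^{R+2}u_b|_G\leq C\tau^{-1}h$. Hence $u_{b'}-u_b=O_{R+2}(\tau^2\lambda^{-2}h;\lambda)$ on $B_b(3)\cap B_{b'}(3)$. The last claim now follows from the identity $\tilde u=u_b+\sum_{b'}\chi_{b'}^2(u_{b'}-u_b)$. \qed

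\section{The perturbation}\label{theperturbation}

The next lemma is the main part of the proof. Put $\theta=\lambda^{-1/(2N)}$, so that $\theta\geq\lambda^{-1}$ and $\theta\rightarrow0$ as $\lambda\rightarrow\infty$.

\begin{lemma}[Perturbation]\label{perturbation}
Let $\lambda$ be large and $\eta\leq\tau^2$. There are a map $\phi:M\rightarrow\R^{k_0}$, a one-form $w$ and at most $C$ one-forms $\xi_\alpha$, all depending smoothly on $t\in[0,1]^{(J+2)N}$, such that
\begin{equation}\label{linear}
(1-\tau)G=d\phi^2+\sym\nabla w+\sum_\alpha\xi_\alpha^2+O_R(\theta\tau;\Lambda).
\end{equation}
They satisfy:
\begin{itemize}
\item[(a)] $\phi=O(1;\Lambda)$, $d\phi=O(1;\Lambda)$ and $w=O(C_\lambda;1)$;
\item[(b)] $|\xi_\alpha|_G\leq C\theta^{1/2}$ and $\nabla\xi_\alpha=O(\tau^{1/2}\Lambda;\Lambda)$;
\item[(c)] for each $x$, all the $\xi_\alpha(x)$ vanish with probability at least $1-\lambda^{-j}$.
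\end{itemize}
\end{lemma}

\textsc{Proof:} we write $S\equiv S'$ if $S-S'=\sym\nabla w$ with $w=O(C_\lambda;1)$. For instance
\begin{equation}\label{parts}
df\odot df'\equiv-f\cdot\nabla^2f'\qquad\textrm{if }f,f'=O(C_\lambda;1).
\end{equation}
A {\em remainder of type} $(\delta,\mu)$, where $\mu\geq\lambda$, is a tensor $S=\delta\tilde G+O(\theta\delta;\mu)$. For such an $S$ and any $\delta'\leq\theta\delta$, Lemma \ref{decomposition} gives
\begin{equation}\label{split}
S=\delta'\tilde G+\delta\sum_{a=1}^NA_a^2\,d\psi_a^2,\qquad A_a=O(1;\mu).
\end{equation}
Each of the three reductions below rewrites the sum in \eqref{split} up to an error $O(\theta\delta';\mu')$. This error and $\delta'\tilde G$ together form a new remainder, of type $(\delta',\mu')$. We start from $\tilde G$, which has type $(1,\lambda)$.

\medskip
\textsc{The profiles:} let $I$ be the set of real numbers at distance at most $1/\lambda$ from $\frac12\mathbb Z$. We need five smooth functions of period one.

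Take a function $\vartheta$ with $\vartheta(x+\frac12)=\vartheta(x)+\pi$ and $|\vartheta^{(m)}|\leq C\lambda^m$ for $m\geq1$, whose values off $I$ lie in $\pi\mathbb Z$. Put $\gamma=\sin\vartheta$. Since $\cos\vartheta$ has mean zero, it has a periodic primitive $\Sigma$ with $\Sigma(0)=0$. This is a rounded sawtooth. We have $\Sigma'^2+\gamma^2=1$ and $\supp\gamma\subset I$.

Take $\kappa$ supported in $I$, with $\int_0^1\kappa^2=1$ and $|\kappa^{(m)}|\leq C\lambda^{m+1/2}$. Let $\Theta$ be the periodic solution of $\Theta''=1-\kappa^2$ with mean zero. Then $|\Theta|\leq C$ and $|\Theta^{(m)}|\leq C\lambda^{m-1}$ for $m\geq1$.

Finally take $0\leq\iota\leq1$ with $\iota=1$ on $I$ and $|\iota^{(m)}|\leq C\lambda^m$, whose support has measure at most $8/\lambda$ in each period.

\medskip
\textsc{First reduction, from $(1,\lambda)$ to $(\theta,\lambda^2)$:} we use Nash's identity
\begin{equation}\label{spiral}
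\big(d(\omega^{-1}Ae^{\ii\omega\psi})\big)^2=A^2d\psi^2+\omega^{-2}dA^2
\end{equation}
for maps into $\mathbb C=\R^2$. Let
\[\omega_a=\lambda^{1+a/N},\qquad v_a=\omega_a^{-1}A_ae^{\ii\omega_a\psi_a}=O(\omega_a^{-1};\omega_a),\qquad v=\sum_av_a.\]
By \eqref{parts} and \eqref{spiral},
\[\sum_aA_a^2d\psi_a^2\equiv dv^2-\sum_a\omega_a^{-2}dA_a^2+2\sum_{a'<a}v_a\cdot\nabla^2v_{a'}=dv^2+O(\theta^2;\lambda^2).\]
Both $v$ and $dv$ are $O(1;\lambda^2)$.

\medskip
\textsc{Second reduction, from $(\theta,\lambda^2)$ to $(\lambda^{-2},\lambda^8)$:} apply \eqref{split} to the new remainder. Let $\varphi_1,\ldots,\varphi_{2N}$ be the real and imaginary parts of the functions $\theta^{1/2}\lambda^{-4}A_ae^{\ii\lambda^4\psi_a}$. Then $d\varphi_r=O(\theta^{1/2};\lambda^4)$ and
\[\theta\sum_aA_a^2d\psi_a^2=\sum_{r=1}^{2N}d\varphi_r^2+O(\lambda^{-4};\lambda^2).\]
We fold these functions into a single one. Set $V_0=0$ and
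\[\Psi_r=V_{r-1}+\varphi_r,\qquad X_r=\lambda^7\Psi_r,\qquad V_r=\lambda^{-7}\Sigma(X_r+t_r),\qquad c_r=\gamma(X_r+t_r).\]
Since $dV_r=\Sigma'(X_r+t_r)\,d\Psi_r$, induction and the chain rule give
\[d\Psi_r,\ dV_r=O(\theta^{1/2};\lambda^8),\qquad V_r=O(\lambda^{-7};\lambda^8),\qquad c_r=O(1;\lambda^8).\]
Moreover
\[dV_r^2+c_r^2d\Psi_r^2=d\Psi_r^2=dV_{r-1}^2+d\varphi_r^2+2\,dV_{r-1}\odot d\varphi_r.\]
By \eqref{parts} the last term is equivalent to $-2V_{r-1}\nabla^2\varphi_r=O(\lambda^{-3};\lambda^8)$. Summing over $r$ and writing $V=V_{2N}$, we obtain
\[\theta\sum_aA_a^2d\psi_a^2\equiv dV^2+\sum_{r=1}^{2N}c_r^2d\Psi_r^2+O(\lambda^{-3};\lambda^8).\]

\medskip
\textsc{Third reduction, performed $J$ times:} put
\[\delta_i=\lambda^{-2-2Ji},\qquad\mu_i=\lambda^{8+(J+2)i}.\]
For $i=0,\ldots,J-1$ we pass from type $(\delta_i,\mu_i)$ to type $(\delta_{i+1},\mu_{i+1})$. Let $\omega=\lambda^{J+1}\mu_i$. Each term $f\,d\psi_a^2$ of \eqref{split}, where $f=\delta_iA_a^2$, receives the next unused index $r$. We put
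\[\Psi_r=\psi_a,\qquad X_r=\omega\psi_a,\qquad c_r=\delta_i^{1/2}A_a\,\kappa(X_r+t_r)=O\big((\lambda\delta_i)^{1/2};\mu_{i+1}\big).\]
With $\Theta$ and $\Theta'$ evaluated at $X_r+t_r$, direct differentiation gives
\[\sym\nabla\Big(\frac{\Theta'}{\omega}f\,d\psi_a-\frac{\Theta}{\omega^2}\,df\Big)=f\,d\psi_a^2-c_r^2d\Psi_r^2+\frac{\Theta'}{\omega}f\,\nabla^2\psi_a-\frac{\Theta}{\omega^2}\nabla^2f.\]
The last two terms are $O(\eta+\lambda^{-2}\delta_{i+1};\mu_{i+1})$. Therefore
\[f\,d\psi_a^2\equiv c_r^2d\Psi_r^2+O(\theta\delta_{i+1};\mu_{i+1}),\]
as required.

Now $\delta_J=\tau$ and $\mu_J\leq\Lambda$. With $N'=(J+2)N$, the three reductions give
\begin{equation}\label{strips}
(1-\tau)\tilde G\equiv dv^2+dV^2+\sum_{r=1}^{N'}c_r^2d\Psi_r^2+O(\theta\tau;\Lambda).
\end{equation}
Each $X_r$ depends only on $t_1,\ldots,t_{r-1}$, and $X_r+t_r\in I$ on $\supp c_r$.

\medskip
\textsc{Sharing the normal directions:} the smooth function
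\[m_r=\sum_{r'<r}\iota(X_{r'}+t_{r'})\geq0\]
counts the earlier strips through a point. Choose $\varrho\in C_c^\infty(-\frac12,\frac12)$ with $\sum_{l\in\mathbb Z}\varrho(x-l/2)^2=1$, and put
\[c_{rl}=c_r\,\varrho(m_r-l/2).\]
Then $c_r^2=\sum_{l=0}^{2N'}c_{rl}^2$.

For fixed $l$, the functions $c_{rl}$ have pairwise disjoint supports. Indeed, if $r<r'$, then $m_{r'}\geq m_r+1$ on $\supp c_r$. So $m_r$ and $m_{r'}$ cannot both be at distance less than $\frac12$ from $l/2$ there.

The frequencies do not decrease with $r$, so $c_{rl}$ obeys the same bound as $c_r$. The product of the amplitude and the frequency in that bound is $\lambda^8$ for the folds. At level $i$ of the third reduction it is
\[(\lambda\delta_i)^{1/2}\mu_{i+1}=\lambda^{J+2i+19/2}\leq\lambda^{3J+8}.\]
By \eqref{numbers} it follows that
\begin{equation}\label{gradient}
dc_{rl},\ \nabla(c_{rl}\,d\Psi_r)=O(\lambda^{-1}\tau^{1/2}\Lambda;\Lambda),\qquad|c_{rl}\,d\Psi_r|_G\leq C\theta^{1/2}.
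\end{equation}

For $0\leq l\leq2j$ define
\[\phi_l=\Lambda^{-1}\sum_rc_{rl}\,e^{\ii\Lambda\Psi_r}.\]
The disjointness of the supports, \eqref{spiral} and \eqref{gradient} give
\[d\phi_l^2=\sum_rc_{rl}^2\,d\Psi_r^2+O(\lambda^{-2}\tau;\Lambda).\]
Let $\phi=(v,V,\phi_0,\ldots,\phi_{2j})$, which has $4j+5=k_0$ real components. Let the $\xi_\alpha$ be the forms $c_{rl}\,d\Psi_r$ with $l>2j$. Then \eqref{strips} and Lemma \ref{smoothing} give \eqref{linear}. Parts (a) and (b) follow from the bounds above.

\medskip
\textsc{End of proof, part} (c): if some $\xi_\alpha(x)\neq0$, then $m_r(x)>j$ for some $r$. So at least $j+1$ of the events $\iota(X_r(x)+t_r)\neq0$ occur. Given $t_1,\ldots,t_{r-1}$, the $r$-th event has probability at most $8/\lambda$. The total probability is therefore at most
\[\binom{N'}{j+1}\Big(\frac8\lambda\Big)^{j+1}.\]
This is less than $\lambda^{-j}$ for large $\lambda$. \qed

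\section{Proof of Proposition \ref{induction}}\label{proofproposition}

Take $\phi$, $w$ and $\xi_\alpha$ from Lemma \ref{perturbation}, and $\tilde u$ from Lemma \ref{smoothing}. We take $\eta$ so small that $C_\lambda\eta\leq\tau^2$ for each of the finitely many constants $C_\lambda$ below. Define
\[z=h\zeta\,\nu\phi+Y,\]
where $Y$ is the field tangent to $\tilde u$ determined by
\begin{equation}\label{tangent}
Y\cdot d\tilde u=\tfrac12h^2\zeta^2w-h\zeta\,\nu\phi\cdot d\tilde u.
\end{equation}
Thus $2z\cdot d\tilde u=h^2\zeta^2w$.

\medskip
\textsc{The tangential part:} for the one-forms $d\tilde u$ and $w$, let us measure the slot of the form with $g_*$, and the slots of its derivatives with $G$. By \eqref{compare} and \eqref{A1}, this multiplies the $G$-norm by at most $\eta/h$.

In this sense $|d\tilde u-du_0|\leq C\eta$, and the derivatives of $d\tilde u$ of orders $1,\ldots,R+1$ are at most $C_\lambda\eta$. Recall that $\nu^Tdu_0=0$. By \eqref{slow}, the right side of \eqref{tangent} and its first $R+1$ derivatives are then at most $C_\lambda\eta h$. The field $Y$ is obtained by applying $d\tilde u\,(d\tilde u^2)^{-1}$ to that one-form, and $d\tilde u^2\geq\frac14g$. Hence $Y=O_{R+1}(C_\lambda\eta h;1)$. Using \eqref{slow} once more,
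\begin{equation}\label{zbound}
|h^{-1}\nabla^mz-\zeta\,\nu\nabla^m\phi|_G\leq C_\lambda\eta,\qquad0\leq m\leq R+1.
\end{equation}
This proves (iv).

\medskip
\textsc{The new defect:} we have the identity
\[du'^2-du^2=dz^2+h^2\sym\nabla(\zeta^2w)+2\,d(u-\tilde u)\odot dz-2\,z\cdot\nabla^2\tilde u.\]
Divide it by $h^2$. By \eqref{zbound} and \eqref{slow}, the first two terms give $\zeta^2(d\phi^2+\sym\nabla w)$ up to $O_R(C_\lambda\eta;1)$. By Lemma \ref{smoothing}, the third term gives $O_R(\tau^2;\Lambda)$.

Since $\nu$ is clean, the same lemma yields $\nu^T\nabla^2\tilde u=O_R(\tau^2h;\lambda)$ on $\supp\zeta$. Also $Y\cdot\nabla^2\tilde u=O_R(C_\lambda\eta h^2;1)$. So the fourth term gives $O_R(\tau^2;\Lambda)$ too. Inserting \eqref{linear}, we find
\begin{equation}\label{newdefect}
H:=h^{-2}D'=fG+\sum_\alpha(\zeta\xi_\alpha)^2+O_R(\theta\tau;\Lambda),\qquad f=1-\zeta^2+\zeta^2\tau.
\end{equation}
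Here $\tau\leq f\leq1$, and $f=\tau$ where $\zeta=1$. For large $\lambda$, Lemma \ref{perturbation} (b), (c) and \eqref{numbers} now give (ii) and the two inequalities in (i). More precisely,
\begin{equation}\label{lowerH}
H\geq\tfrac12fG+\sum_\alpha(\zeta\xi_\alpha)^2.
\end{equation}

\medskip
\textsc{Derivatives of the new defect:} let $1\leq m\leq R$. In $\nabla^mH$ we measure the two slots of the tensor with $H$ and the $m$ derivative slots with $G$. We claim that the result is at most $C\Lambda^m$.

For the first and last terms of \eqref{newdefect} this follows from \eqref{lowerH} and \eqref{A2}, since the derivatives of $f$ are at most $C\eta\leq Cf$. For the middle term, \eqref{lowerH} gives $|\zeta\xi_\alpha|_H\leq1$. By Lemma \ref{perturbation} (b), the derivative of order $l\geq1$ of $\zeta\xi_\alpha$ has $G$-norm at most $C\tau^{1/2}\Lambda^l$. Measuring the slot of the form with $H$ costs a factor at most $(2/\tau)^{1/2}$. Leibniz's rule now proves the claim.

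The metric $G'=h'^{-2}D'=\sigma^{-2}H$ satisfies
\begin{equation}\label{newG}
G'\geq\tfrac12(\lambda\Lambda)^2G.
\end{equation}
Hence $|\nabla^mG'|_{G'}\leq C\lambda^{-m}\leq1$, which completes (i).

\medskip
\textsc{End of proof, part} (iii): for a tensor $T$ of rank $m\geq2$, \eqref{newG} and \eqref{numbers} give
\[h'^{-1}|T|_{G'}\leq2^{m/2}\tau^{-1/2}(\lambda\Lambda)^{1-m}\,h^{-1}|T|_G\leq\tfrac12h^{-1}|T|_G.\]
In particular $[u]_{D',h'}\leq\frac12\tau^{-1}$. By \eqref{zbound} we have $h^{-1}|\nabla^mz|_G\leq C\Lambda^{m-1}$, so the first inequality gives $[z]_{D',h'}\leq C\tau^{-1/2}\leq\frac12\tau^{-1}$.

Let $\nu'$ be a clean block orthogonal to $\nu$. Then \eqref{zbound} gives $h^{-1}|\nu'^T\nabla^mu'|_G\leq2\tau^2$ on $\supp\zeta$. The factor $\frac12$ above shows that $\nu'$ stays clean. \qed

\section{The initial step and proof of Theorem \ref{main}}\label{proofmain}

The second assertion of the theorem follows from the first and Theorem \ref{nk} (a), because embeddings are open in $C^1$. To prove the first, we may assume $\beta\leq2$. Choose
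\[s<s_1<s_2<\min\Big\{\frac\beta2,\frac{1+s}2\Big\},\qquad a=\frac12+\frac1{2s_1}.\]
Then $a-1\geq\frac14(1-s)\geq6/J$, and \eqref{numbers} gives
\begin{equation}\label{rate}
\tau^{aJ}\leq\tau^4\sigma^J.
\end{equation}
Since $as<\frac12(1+s)$, we can fix $\epsilon\in(0,\frac12)$ with
\begin{equation}\label{gain}
(1-\epsilon)\frac{1+s}2>as.
\end{equation}

\textsc{The cut-off functions:} cover $M$ by contractible open sets $U_1,\ldots,U_K$. Take $f_b\in C_c^\infty(U_b;[0,1])$ with $\max_bf_b=1$ everywhere. Fix an integer $P\geq2K/\epsilon$ and disjoint open intervals $I_1,\ldots,I_P\subset(0,1)$, with midpoints $y_l$. Let $\rho_l:\R\rightarrow[0,1]$ be smooth, zero near $y_l$ and one off $I_l$. Put
\[\zeta_l=\prod_{b=1}^K\rho_l(f_b).\]
At each point, $\zeta_l\neq1$ for at most $K$ values of $l$.

The support of $\zeta_l$ lies in the open set where no $f_b$ equals $y_l$. On that set the least $b$ with $f_b>y_l$ is locally constant. So every vector bundle over $M$ is trivial there.

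We now fix $\lambda$ large and then $\eta$ small.

\medskip
\textsc{The initial step:} take a $C^1$ isometric immersion, contract it slightly and smooth it. This gives a smooth $u_0$, as close to the given map in $C^1$ as we wish, such that $g-du_0^2$ is positive and as small as we wish. Fix $\delta>0$ with $g-du_0^2\geq2\delta g_*$. Since $k\geq Jk_0$, for each $\zeta_l$ there are $J$ mutually orthogonal blocks. We fix them.

For small numbers $\ell_0$ and $h_0$, chosen in this order, put
\[\underline\delta_i=\delta\Big(\frac\tau4\Big)^{Ji},\qquad\ell_i=\ell_0\tau^{Ji/(2s_2)},\qquad h_i=h_0\tau^{aJi}.\]
Let $g_i$ be the mollification of $g$ at scale $\ell_i$. We have $\beta>2s_2$ and $a>\frac12+\frac1{2s_2}$, and $\lambda$ is large. So, by Lemma \ref{mollification} (a), we can arrange that for all $i\geq0$
\begin{equation}\label{metrics}
|\nabla^m(g_{i+1}-g_i)|\leq\underline\delta_{i+1}\ell_{i+1}^{-m}\quad(0\leq m\leq R),\qquad h_i\leq\tau\ell_i\underline\delta_i^{1/2}.
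\end{equation}
We can also arrange that $D_0=g_0-du_0^2$ satisfies $\delta g_*\leq D_0\leq2(g-du_0^2)$, that $(D_0,h_0)$ is admissible, and that $[u_0]_{D_0,h_0}\leq\tau^2$.

Finally, every admissible pair has $G\geq h^{-1}g_*$. So, if $h_0$ is small, \eqref{slow} holds for all our cut-off functions and blocks whenever $h\leq h_0$.

\medskip
\textsc{A stage:} stage $i$ starts from a map $u$ whose defect $D=g_i-du^2$ satisfies
\begin{equation}\label{stage}
(D,h_i)\textrm{ is admissible},\qquad D\geq\underline\delta_ig_*,\qquad[u]_{D,h_i}\leq\tau^2.
\end{equation}
In particular all blocks are clean. Take $\zeta=\zeta_l$ with $l\equiv i$ modulo $P$. Apply Proposition \ref{induction} $J$ times, once with each block of $\zeta_l$. The lower bound in \eqref{A1} is preserved because $\sigma\leq\tau/2$. The conditions $D\leq\eta^2g_*$ and $|du-du_0|\leq\eta$ are checked below.

We arrive at a map $\bar u$ with defect $\bar D\geq2\underline\delta_{i+1}g_*$ and height $\bar h=\sigma^Jh_i$. By \eqref{rate}, $h_{i+1}\leq\tau^4\bar h$. The next stage starts from $\bar u$, with defect
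\[D^+=\bar D+g_{i+1}-g_i.\]
By \eqref{metrics} we have $\frac12\bar D\leq D^+\leq2\bar D$ and, for $1\leq m\leq R$,
\[|\nabla^mD^+|_{D^+}\leq C\Big(\bar h^{-m}+\big(\ell_{i+1}\underline\delta_{i+1}^{1/2}\big)^{-m}\Big)\leq C\tau h_{i+1}^{-m}.\]
Also $[\bar u]_{D^+,h_{i+1}}\leq C\tau^4\tau^{-1}$. For large $\lambda$ these bounds give \eqref{stage} for $i+1$.

\medskip
\textsc{Convergence in $C^1$:} number the steps of all stages consecutively by $q=0,1,\ldots$. Let $z_q$ be the increment at step $q$. Let $d_q(x)$ be the largest eigenvalue, with respect to $g_*$, of the defect entering that step. Let $n_q(x)$ be the number of earlier steps whose cut-off function differs from one at $x$. Then
\begin{equation}\label{missed}
n_q\leq JK+\frac KPq\leq JK+\frac\epsilon2q.
\end{equation}
We use parts (i) and (ii) of the proposition, and allow a factor two at every step for the change of metric. This gives
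\[d_q\leq4^{-q}16^{n_q}d_0\leq C2^{-q}d_0.\]
Part (iv) gives $|dz_q|\leq C_\lambda d_q^{1/2}$. So the sum of the $|dz_q|$ is at most $C_\lambda\sup d_0^{1/2}$, and the sum of the $|z_q|$ is at most $C_\lambda h_0$.

These constants do not depend on $u_0$. If $\sup d_0$ is small enough, the conditions $D\leq\eta^2g_*$ and $|du-du_0|\leq\eta$ therefore hold at every step, by induction. The series $u_0+\sum z_q$ converges in $C^1$ to an isometric immersion of $(M,g)$, as close to $u_0$ as we wish. This holds for every choice of the parameters $t$.

\medskip
\textsc{Convergence in $W^{1+s,p}$:} we now choose these parameters. Put
\[\mathcal E_q=\int_M(\tau^{n_q}d_q)^p.\]
Consider step $q$ at a point $x$, before any change of metric. If $\zeta(x)=1$, part (ii) shows that the integrand is multiplied by a factor whose expectation is at most $(2\tau)^p+\tau^p\leq(3\tau)^p$. If $\zeta(x)\neq1$, then $n_q(x)$ increases by one, and by part (i) the factor is at most $(2\tau)^p$.

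By Fubini's theorem we can choose $t$ so that $\mathcal E_{q+1}\leq(6\tau)^p\mathcal E_q$, the change of metric included. From here on the constants may depend on everything except $q$. For large $\lambda$, \eqref{missed} gives
\[\|d_q\|_{L^p}\leq C(6\tau^{1-\epsilon/2})^q\leq C\tau^{(1-\epsilon)q}.\]
The height at step $q$ is at least $h_0\tau^{a(q+J)}$. So part (iv) yields
\[\|dz_q\|_{L^p}\leq C\tau^{(1-\epsilon)q/2},\qquad\|\nabla^2z_q\|_{L^p}\leq C\tau^{(1-\epsilon-a)q}.\]
By Lemma \ref{interpolation},
\[\|dz_q\|_{W^{s,p}}\leq C\tau^{q\left((1-\epsilon)(1+s)/2-as\right)}.\]
This is summable by \eqref{gain}, so the limit belongs to $W^{1+s,p}$.

\medskip
\textsc{Manifolds with boundary:} regard $M$ as a domain in a closed manifold, and extend $g$ and $u_0$ to a neighbourhood of $M$. The construction of $z_q$ at a point uses only the data within $G$-distance $C/\lambda$ of it. By \eqref{A1} this is a $g_*$-distance less than $h^{1/2}$. We can therefore run the same iteration, shrinking the neighbourhood by $h^{1/2}$ at each step. The total loss is at most $Ch_0^{1/2}$, which is as small as we wish. \qed

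\section{The obstruction and proof of Theorem \ref{order}}\label{obstruction}

The lower bound rests on the fact that a derivative of an isometric immersion can move fast only in the $k$ normal directions. The argument is in the spirit of Gromov's estimates for H\"older maps into Carnot groups (cf. \cite{G2}). It uses the commutator estimate of \cite{CET}, which was applied to isometric immersions in \cite{CLS}.

\begin{proposition}\label{lower}
Let $1\leq k<m$ be integers, and suppose that
\[2m<n,\qquad2m-k\leq p\leq\infty,\qquad\frac m{2m-k}<s<1.\]
Then there is a $C^1$ isometric immersion of the Euclidean unit ball $B\subset\R^n$ into $\R^{n+k}$ which is not a $C^1$ limit of isometric immersions of class $C^1\cap W^{1+s,p}$.
\end{proposition}

\textsc{Proof:} write $x=(x',x'')\in\R^m\times\R^{n-m}$. Let $\pi$ be the projection onto the coordinates $m+1,\ldots,2m$. Consider the rotations of $\R^{n-m}$
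\[Q(x')=\exp\sum_{i=1}^mx_i\,(e_{m+i}\otimes e_n-e_n\otimes e_{m+i}).\]
The map $F(x')=\pi Q(x')e_n=x'\sin|x'|/|x'|$ is a diffeomorphism of $\{|x'|\leq\frac12\}$ onto a ball of radius greater than $\frac25$.

For small $\epsilon>0$ choose a smooth $\chi:[0,\infty)\rightarrow[0,1]$ which equals one near $0$, vanishes on $[\epsilon,\infty)$ and satisfies $|r\chi'(r)|\leq\epsilon$. Put
\[f_0(x)=\big(x',\,Q(\chi(|x''|)x')\,x''\big).\]
Its differential is within $C\epsilon$ of a rotation at every point, and $\pi\partial_nf_0(x)=F(x')$ for $|x''|\leq r_0$, where $r_0>0$ is small. Theorem \ref{nk} (b) gives a $C^1$ isometric immersion $f:B\rightarrow\R^{n+1}\subset\R^{n+k}$ with $|Df-Df_0|<\frac1{20}$.

Suppose that $u\in C^1\cap W^{1+s,p}$ is isometric and $|Du-Df|<\frac1{20}$. Let $u_\ell$ be its mollification and $\Phi_\ell=\pi\partial_nu_\ell$. For small $\ell$ we have $|\Phi_\ell-F|<\frac15$ on $\Omega=\{|x'|\leq\frac12,\ |x''|\leq r_0\}$. By degree theory, the image of each $\Phi_\ell(\cdot,x'')$ contains the ball of radius $\frac15$. Hence
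\begin{equation}\label{degree}
\int_\Omega|\det D_{x'}\Phi_\ell|\geq c>0,
\end{equation}
with $c$ independent of $\ell$.

Split $\partial_i\partial_nu_\ell=A_i+B_i$ into its parts normal and tangent to $u_\ell$. Both are bounded by $|D^2u_\ell|$. The tangent part is given by the Christoffel symbols of $g_\ell=du_\ell^2$, so also $|B_i|\leq C|Dg_\ell|$. The exterior product of more than $k$ of the $A_i$ vanishes. Therefore
\[|\det D_{x'}\Phi_\ell|\leq C|D^2u_\ell|^k\,|Dg_\ell|^{m-k}.\]
Since $k+2(m-k)\leq p$, H\"older's inequality and Lemma \ref{mollification} (b) give
\[\int_\Omega|\det D_{x'}\Phi_\ell|\leq C\ell^{k(s-1)+(m-k)(2s-1)}=C\ell^{s(2m-k)-m}.\]
This tends to zero with $\ell$, contradicting \eqref{degree}. \qed

\medskip
\textsc{Proof of Theorem \ref{order}:} let $m=\lfloor\frac12\min\{n-1,p\}\rfloor$. Proposition \ref{lower} applies to every $k$ with $1\leq k<(2-1/s)m$. Hence
\[k_*\geq(2s-1)\max\{1,m\}\geq\frac{2s-1}4\min\{n,p\}.\]
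For $p\leq n$ the upper bound follows from Theorem \ref{main}. For $p>n$ apply that theorem with $s'=\frac12(1+s)$ and $p'=4n/(1-s)$, which requires $k\geq32C_0n(1-s)^{-4}$. Since $s'-n/p'>s$, the Sobolev embedding gives
\[W^{1+s',p'}\subset C^{1,s'-n/p'}\subset W^{1+s,p}.\]
This completes the proof. \qed

\section{Appendix: Sobolev spaces and mollification}

For $0<s<1$ and $p<\infty$, the space $W^{s,p}$ consists of the $f\in L^p$ for which
\[\iint\frac{|f(x)-f(y)|^p}{|x-y|^{n+sp}}\,dx\,dy<\infty.\]
The space $W^{1+s,p}$ consists of the $f\in W^{1,p}$ with $df\in W^{s,p}$. On a compact manifold both are defined with a finite atlas. The following inequality is classical.

\begin{lemma}[Interpolation]\label{interpolation}
$\|f\|_{W^{s,p}}\leq C\|f\|_{L^p}^{1-s}\|f\|_{W^{1,p}}^s$.
\end{lemma}

Let $f_\ell=f*\varphi_\ell$, where $\varphi$ is a standard even mollifier. On a manifold we mollify in charts, after multiplying by a partition of unity.

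\begin{lemma}[Mollification]\label{mollification}
\
\begin{itemize}
\item[(a)] If $f\in C^\beta$, $0<\beta\leq2$ and $\ell'\leq\ell$, then $\|f_\ell-f\|_0\leq C\ell^\beta$ and $\|\nabla^m(f_{\ell'}-f_\ell)\|_0\leq C\ell^\beta\ell'^{-m}$.
\item[(b)] Let $u\in W^{1+s,p}$, $2\leq p\leq\infty$, be an isometric immersion of a Euclidean domain. Then, on compact subsets of the interior,
\[\|D^2u_\ell\|_{L^p}\leq C\ell^{s-1},\qquad\|D(du_\ell^2)\|_{L^{p/2}}\leq C\ell^{2s-1}.\]
\end{itemize}
\end{lemma}

\textsc{Proof:} the first bound in (a) follows from Taylor's formula. The second follows from the first and the identity $f_{\ell'}-f_\ell=(f-f_\ell)_{\ell'}-(f-f_{\ell'})_\ell$.

For (b), recall that $\|Du(\cdot+y)-Du\|_{L^p}\leq C|y|^s$ locally. This gives the first bound. Put $\Delta=Du(y)-Du(y')$. Since $Du^TDu=\operatorname{Id}$,
\[\operatorname{Id}-Du_\ell^TDu_\ell(x)=\frac12\iint\varphi_\ell(x-y)\varphi_\ell(x-y')\,\Delta^T\Delta\,dy\,dy'.\]
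Differentiating in $x$ and applying Minkowski's inequality gives the second bound. \qed

\begin{thebibliography}{99}

\bibitem{BV} T. Buckmaster, V. Vicol, {\em Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. 189 (2019), 101--144.

\bibitem{CHI} W. Cao, J. Hirsch, D. Inauen, {\em A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem{CHIL} W. Cao, J. Hirsch, D. Inauen, M. Lewicka, {\em Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$}, arXiv:2603.28909.

\bibitem{CET} P. Constantin, W. E, E. S. Titi, {\em Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem{CLS} S. Conti, C. De Lellis, L. Sz\'ekelyhidi Jr., {\em $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, in Nonlinear partial differential equations, Abel Symp. 7, Springer, 2012, 83--116; arXiv:0905.0370.

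\bibitem{DMP} B. Dacorogna, P. Marcellini, E. Paolini, {\em Lipschitz-continuous local isometric immersions: rigid maps and origami}, J. Math. Pures Appl. 90 (2008), 66--81.

\bibitem{FF} H. Federer, W. H. Fleming, {\em Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

\bibitem{GR} V. Giri, R.-O. Radu, {\em The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024), 691--768.

\bibitem{G2} M. Gromov, {\em Carnot--Carath\'eodory spaces seen from within}, in Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

\bibitem{G} M. Gromov, {\em Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. 54 (2017), 173--245.

\bibitem{H} L. H\"ormander, {\em The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{I} D. Inauen, {\em Flexibility of codimension one $C^{1,\theta}$ isometric immersions}, arXiv:2603.08382.

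\bibitem{IL} D. Inauen, M. Lewicka, {\em Flexibility for the Monge--Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

\bibitem{JP} R. L. Jerrard, M. R. Pakzad, {\em Sobolev spaces of isometric immersions of arbitrary dimension and codimension}, arXiv:1405.4765.

\bibitem{Ka} A. K\"all\'en, {\em Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978), 29--50.

\bibitem{K} N. H. Kuiper, {\em On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem{L} M. Lewicka, {\em Full flexibility of isometric immersions of metrics with low H\"older regularity in Poznyak theorem's dimension}, arXiv:2511.16305.

\bibitem{LL} M. Lewicka, H. Li, {\em Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films}, arXiv:2607.15838.

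\bibitem{LPS} S. Li, M. R. Pakzad, A. Schikorra, {\em Fractional Sobolev isometric immersions of planar domains}, arXiv:2103.01723.

\bibitem{M} \'A. D. Mart\'inez, {\em $C^{1,1-\epsilon}$ isometric embeddings}, arXiv:2409.00440.

\bibitem{N} J. Nash, {\em $C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{NN} I. Newell, L. Nguyen, {\em Cartan's and Gauss's equations and rigidity theorems for isometric embeddings in low Sobolev regularity}, arXiv:2607.02412.

\bibitem{T} C. Tompkins, {\em Isometric embedding of flat manifolds in Euclidean space}, Duke Math. J. 5 (1939), 58--61.

\end{thebibliography}

\end{document}
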